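\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\KL}{\mathrm{KL}}

\title{Maximum Likelihood Factor Analysis of High-dimensional Gaussian Data with Many Factors and Arbitrary Loadings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how many factors exploratory factor analysis can support when the number of variables $p$ exceeds the sample size $n$. We allow $q\le n/4$ factors and $p\le e^{cn}$, and place no condition on the loadings or the uniquenesses. Every global maximizer of the unrestricted likelihood recovers the factor space at the rate $q/\sqrt{np}$. Its uniquenesses follow the $\chi^2_{n-q}$ law of a regression on observed factors, with an error of order $q/\sqrt p$ on average over the variables. Both rates are minimax optimal. So the regression law is attainable exactly when $q=o(\sqrt p)$, and uniformly $\sqrt n$-consistent estimation of the uniquenesses is possible exactly when $q=O(\sqrt p)$. A matrix-free iteration reaches the same thresholds with a polylogarithmic number of partial singular value decompositions.
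\end{abstract}

\section{Introduction}\label{sec:intro}

A $q$-factor model for a $p$-variate Gaussian sample writes the covariance matrix as $\Sigma=\Lambda\Lambda^\top+\Psi$. Here $\Lambda$ is a $p\times q$ matrix of loadings and $\Psi$ is a diagonal matrix of positive uniquenesses $\psi_1,\ldots,\psi_p$. Maximum likelihood (ML) estimation in this model goes back to \cite{lawley,joreskog}, and its theory for fixed $p$ to \cite{ar}. In genomics and imaging, $p$ is far larger than the sample size $n$. The ML estimator can still exist there \cite{rs}, and Dai, Dutta and Maitra \cite{ddm} made it practical for tens of thousands of variables. It remains to say when the estimates can be trusted. An exploratory analysis does not know how many factors there are, how strong they are, or how many variables they affect. The answer should therefore not presuppose any of these things.

The main results for large $p$ are due to Bai and Li \cite{bl12,bl16}; see \cite{barigozzi} for a review. They show that the ML estimates behave as if the factors were observed. They take $q$ to be fixed and correctly specified, the loadings to be bounded, and $\Lambda^\top\Psi^{-1}\Lambda/p$ to have a positive definite limit. They also confine the estimated uniquenesses to a compact subset of $(0,\infty)$. This excludes Heywood cases, in which an estimated uniqueness is zero.

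Weak and superfluous factors are better understood for principal components \cite{cy,ltwx}. With unequal uniquenesses, spectral methods have guarantees when $\Psi$ is known or separately estimable \cite{lr}, or when the loadings are incoherent \cite{zcw}. Owen and Wang \cite{ow} identify weak factors in unequal noise as a gap in the theory and study it by simulation. For $\Psi=\sigma^2I$ and fixed $q$, Passemier, Li and Yao \cite{ply} find the bias of the ML estimate of $\sigma^2$. Their formula foreshadows the orders $q/n$ and $q/\sqrt{np}$ that appear below.

Here we give a finite-sample theory of the unrestricted ML estimator that is uniform over all $\Lambda$ and $\Psi$ and allows $q$ to be proportional to $n$. The estimator turns out to be minimax optimal for the factor space. For the uniquenesses there is a threshold at $q\asymp\sqrt p$, whatever the ratio $p/n$. Below it, ML reproduces the sampling distribution that would hold with observed factors. Above it, no method does.

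Section \ref{sec:meth} states the guarantees for ML and for a matrix-free iteration. Section \ref{sec:perf} shows that they are optimal, and Section \ref{sec:dis} discusses their scope. All proofs are in the supplement, whose sections carry the prefix ``S''.

\section{Methodology}\label{sec:meth}

\subsection{Background and preliminaries}

Take $n+1$ observations and remove their mean by an orthogonal transformation. The unbiased sample covariance matrix is then $S=(s_{jk})=Y^\top Y$, where
\begin{equation}\label{eq:model}
Y=M+E\Psi^{1/2}
\end{equation}
is $n\times p$ and $E$ has independent $\cN(0,1/n)$ entries. With \emph{Gaussian factors}, $M=n^{-1/2}Z\Lambda^\top$ for an $n\times q$ standard Gaussian matrix $Z$ independent of $E$. Unless stated otherwise, $M$ may be any matrix of rank at most $q$ that is fixed or independent of $E$. This covers overfitted models, as well as dependent or non-Gaussian factors. We write $y_j$, $\mu_j$ and $e_j$ for the columns of $Y$, $M$ and $E$.

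The letters $c$ and $C$ denote positive absolute constants that may change between occurrences. For a sufficiently small absolute constant $c_0$, we assume throughout that
\begin{equation}\label{eq:dims}
4\le 4q\le n<p\le e^{c_0n},
\qquad\text{and we set}\qquad m=n-q,\quad \kappa=\sqrt{p/n}.
\end{equation}

An \emph{ML estimator} $(\hat\Lambda,\hat\Psi)$ is any measurable choice of a global minimizer of
\[
F(\Sigma)=\log\det\Sigma+\Tr\Sigma^{-1}S
\]
over positive definite $\Sigma=\Lambda\Lambda^\top+\Psi$, with $\Lambda\in\RR^{p\times q}$ and $\Psi$ diagonal and nonnegative. Heywood cases are allowed. The regression factor scores are $\hat Z=Y\hat\Sigma^{-1}\hat\Lambda$. Let $\hat P$ be the projection onto the orthogonal complement of their span.

Let $\cP$ be the set of orthogonal projections of $\RR^n$ of rank $m$. We assess an estimate $P\in\cP$ by the common variation that it leaves in the residuals,
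\[
\cR(P)=\frac1p\sum_{j=1}^p\min\big\{\|P\mu_j\|^2/\psi_j,\ 1\big\}.
\]
If the factors were observed, we would know a $P_0\in\cP$ with $P_0M=0$. Regression would then give the estimates $d_j=\|P_0y_j\|^2$, for which $nd_j/\psi_j\sim\chi^2_m$. For any estimator $d=(d_1,\ldots,d_p)$, we measure the distance from this law by
\[
\cD(d)=\frac1p\sum_{j=1}^p\sup_f\Big|\EE f\big(\sqrt n\,d_j/\psi_j\big)-\EE f\big(\chi^2_m/\sqrt n\big)\Big|.
\]
The supremum is over 1-Lipschitz $f:\RR\to[-1,1]$, and the scaling gives $\chi^2_m/\sqrt n$ a variance between $3/2$ and $2$. The error after correcting for degrees of freedom is
\[
\cE(d)=\frac1p\sum_{j=1}^p\EE\min\Big\{\Big|\frac{nd_j}{m\psi_j}-1\Big|,\ 1\Big\}.
\]
Some truncation and averaging are unavoidable with arbitrary loadings. A Gaussian factor that loads only on variable $j$ cannot be distinguished from an increase in $\psi_j$.

\subsection{Accuracy of the maximum likelihood estimator}

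\begin{theorem}\label{thm:ml}
Assume \eqref{eq:model} and \eqref{eq:dims}. Almost surely, the minimum of $F$ is attained and $\hat P\in\cP$. For every $M$, every $\Psi$ and every ML estimator, the following hold.
\begin{enumerate}
\item[(a)] With probability at least $1-1/p$, we have $\cR(\hat P)\le Cq/\sqrt{np}$.
\item[(b)] The uniquenesses satisfy
\[
\cD(\hat\psi)\le C\frac{q}{\sqrt p},\qquad
\cE(\hat\psi)\le\frac{C}{\sqrt n}\Big(1+\frac q{\sqrt p}\Big).
\]
\item[(c)] If the factors are Gaussian and $q\log p\le c_0n$, then
\[
\EE\min\big\{p^{-1}\KL\big(\cN(0,\Sigma)\,\|\,\cN(0,\hat\Sigma)\big),\ 1\big\}\le Cq/n.
\]
\end{enumerate}
\end{theorem}
\begin{proof}
See Section \ref{s:ml}.
\end{proof}

To interpret (a), suppose that the ratios $\|\mu_j\|^2/\psi_j$ are bounded. Let $u$ be a left singular vector of $M\Psi^{-1/2}$ with singular value $\sqrt\theta$. Then $\|\hat Pu\|^2=O(q\kappa/\theta)$. Thus ML recovers every factor of strength $\theta\gg q\sqrt{p/n}$, with no eigengap. For bounded $q$, this is the order of the detection threshold for principal components in white noise \cite{bbp}.

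For (b), suppose that $q=o(\sqrt p)$. By Markov's inequality, the usual confidence interval based on $n\hat\psi_j/\psi_j\sim\chi^2_{n-q}$ has asymptotically correct coverage for all but $o(p)$ of the variables. The correction $n/(n-q)$ matters once $q$ is of order $\sqrt n$. If $q$ is proportional to $n$, the uncorrected estimator is inconsistent, as in the problem of Neyman and Scott \cite{ns}.

The proof has two main parts. We first show that any $(P,d)$ with $d_j\ge\|Py_j\|^2$ is accurate once $\sum_j\log d_j$ is not much larger than its value under observed factors. We then show that the ML estimator has this property. A convexity inequality cancels the unbounded contribution of the loadings to $\log\det\hat\Sigma$, and the boundary optimality conditions control the Heywood variables.

\subsection{Matrix-free computations}

The likelihood is not concave, so a local optimizer need not find its global maximum. The following iteration attains the guarantees of Theorem \ref{thm:ml}(a,b), up to one additional term, without doing so. Put
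\[
b=q\kappa+pq/n^2 .
\]
Start from $d^{(0)}_j=s_{jj}$. Given $d=d^{(t)}$ and $D=\diag(d)$, let $U$ and $V$ contain the $q$ leading left and right singular vectors of $YD^{-1/2}$. Let $h_j=(VV^\top)_{jj}$ and set
\begin{equation}\label{eq:iter}
P^{(t+1)}=I-UU^\top,\qquad
d_j^{(t+1)}=\min\big\{s_{jj},\ \|P^{(t+1)}y_j\|^2+40\kappa h_jd_j\big\}.
\end{equation}
Stop at the first $t\ge1$ with $\sum_j\log(d_j^{(t)}/d_j^{(t+1)})\le b$, and return $(P,d)=(P^{(t)},d^{(t)})$.

Each step needs one partial singular value decomposition and $O(pq)$ further operations. This is the cost of one profile likelihood evaluation in \cite{ddm}, and no $p\times p$ matrix is formed. We treat these decompositions as exact.

With $0$ in place of $40\kappa$, \eqref{eq:iter} is the alternation of \cite{ow}, which is stopped early because uniquenesses can collapse to zero. With $1$ in its place, and leading singular values above one, it is the classical fixed-point iteration for the likelihood equations \cite{lawley,sf}. The larger coefficient prevents collapse. Rescaling variables iteratively while preserving a lower bound on their scales is also the idea behind \cite{kkmr}, in sparse regression.

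\begin{theorem}\label{thm:alg}
Assume \eqref{eq:model} and \eqref{eq:dims}, and let $L=1+\max_j\log^+(s_{jj}/\psi_j)$. For every $M$ and $\Psi$, with probability at least $1-1/p$, the iteration stops within $CL\log(pL)$ steps and
\[
\cR(P)\le C\Big(\frac q{\sqrt{np}}+\frac q{n^2}\Big).
\]
With any convention for $d$ when the iteration does not stop,
\[
\cD(d)\le C\Big(\frac q{\sqrt p}+\frac q{n^{3/2}}\Big),\qquad
\cE(d)\le\frac C{\sqrt n}\Big(1+\frac q{\sqrt p}\Big).
\]
For $p\le n^3$, these are the rates of Theorem \ref{thm:ml}.
\end{theorem}
\begin{proof}
See Section \ref{s:alg}.
\end{proof}

\section{Performance evaluations}\label{sec:perf}

We now compare these two estimators with all functions of $Y$, regardless of computational cost.

\begin{theorem}\label{thm:low}
Assume \eqref{eq:dims} and Gaussian factors, and put $\rho=q/\sqrt p$. All estimators $P\in\cP$ and $d$ satisfy
\[
\sup_{\Lambda,\Psi}\EE\,\cR(P)\ge\frac{cq}{\sqrt{np}},\qquad
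\sup_{\Lambda,\Psi}\cD(d)\ge c\min\{\rho,1\},\qquad
\sup_{\Lambda,\Psi}\cE(d)\ge\frac{c\min\{\rho,\sqrt\rho\}}{\sqrt n}.
\]
The first bound holds even if $\Psi$ is known.
\end{theorem}
\begin{proof}
See Section \ref{s:low}.
\end{proof}

Since $\cR\le1$ and $\cD\le2$, ML is minimax rate optimal for both criteria throughout \eqref{eq:dims}. In particular, ignorance of $\Psi$ costs only a constant factor in recovering the factor space. The three theorems together give the thresholds.

\begin{corollary}
Consider Gaussian factors and dimensions satisfying \eqref{eq:dims} with $p\to\infty$.
\begin{enumerate}
\item[(a)] Some estimator has $\sup_{\Lambda,\Psi}\cD\to0$ if and only if $q=o(\sqrt p)$.
\item[(b)] Some estimator has $\sup_{\Lambda,\Psi}\cE=O(n^{-1/2})$ if and only if $q=O(\sqrt p)$.
\end{enumerate}
Whenever either property is attainable, both ML and the iteration \eqref{eq:iter} attain it.
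\end{corollary}

\section{Discussion}\label{sec:dis}

With Gaussian noise and $p>n$, ML factor analysis needs no assumption on factor strength, incoherence or the range of the uniquenesses. Within \eqref{eq:dims}, the number of factors that can be treated as observed is set by the number of variables. When $p\gg n^2$, it can be a fixed fraction of the sample size.

Our results have limits. They average over the variables and use Gaussian noise, whereas the stronger loading assumptions of \cite{bl12} yield a limit law for each variable under moment conditions. Theorem \ref{thm:ml} concerns global maximizers, and we do not show that EM or the method of \cite{ddm} finds one. The constants, including the 40 in \eqref{eq:iter}, were chosen for the proofs and have not been tuned on data. Finally, for $\rho\gg1$ we only place the minimax value of $\sqrt n\,\cE$ between $c\sqrt\rho$ and $C\rho$.

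\setcounter{section}{0}
\setcounter{equation}{0}
\renewcommand{\thesection}{S\arabic{section}}
\renewcommand{\theequation}{S\arabic{equation}}

\section{Supplement to the methodology}

Both estimators are equivariant under rescaling of the variables, so we take $\Psi=I$. We condition on $M$ and fix $P_0\in\cP$ with $P_0M=0$. Write
\[
r_j(P)=\|Py_j\|^2,\qquad x_j^0=r_j(P_0)=\|P_0e_j\|^2 .
\]
The constant $c_0$ is chosen last. Note that $n\ge1/c_0$ and $1\le q\kappa\le b\le p$. The phrase \emph{with high probability} means with probability at least $1-Ce^{-cn}$, which is at least $1-1/p$ for small $c_0$. The operator, Frobenius and nuclear norms are $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_*$. A subscript $T$ on a matrix selects the columns in $T$.

\subsection{Gaussian estimates}

We use three standard facts.
\begin{itemize}
\item The extreme singular values of a $k\times l$ standard Gaussian matrix, $k\ge l$, lie between $\sqrt k\pm(\sqrt l+t)$. Each side fails with probability at most $e^{-t^2/2}$ \cite{ds}.
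\item For $0<\eta<1$, $\Pr(\chi^2_k\le\eta k)\le(e\eta)^{k/2}$.
\item By comparing volumes, the unit sphere of $\RR^k$ has an $\eta$-net of size at most $(1+2/\eta)^k$. The same argument applies to orthonormal $k\times q$ frames. So the projections of $\RR^k$ of rank $k-q$ have an $\eta$-net in operator norm of size at most $(1+4/\eta)^{kq}$.
\end{itemize}

\begin{lemma}\label{lem:gauss}
There is an absolute $\tau\in(0,1/2)$ such that, with high probability:
\begin{enumerate}
\item[(i)] $\|E\|\le3\kappa$, and $1/2\le x_j^0\le\|e_j\|^2\le2$ for all $j$;
\item[(ii)] $\|E_T\|^2\le10\kappa$ whenever $|T|\le2q$;
\item[(iii)] $\|P_0Ev\|\ge c\kappa^{-6}\|v\|$ whenever $v$ has at most $2q$ nonzero entries;
\item[(iv)] for every $P\in\cP$, fewer than $2q$ indices satisfy $r_j(P)<\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from the singular value bound, chi-square concentration, $m\ge3n/4$ and $p\le e^{c_0n}$. We bound the probability that (i) holds and another part fails. Since $2q\le n/2$, there are at most $(2e\kappa^2)^{n/2}\le e^{(\kappa-0.15)n}$ sets of size $2q$.

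For (ii), take $t^2=2\kappa n$ in the singular value bound and use $(1+2^{-1/2}+\sqrt{2\kappa})^2\le10\kappa$.

For (iii), let $\eta<1/4$ and take an $\eta/(3\kappa)$-net of the unit sphere on each support. If a unit vector on that support has $\|P_0Ev\|\le\eta$, then some net point has $\|P_0Ev'\|\le2\eta$. For a fixed point this has probability at most $(4\eta)^m$. The total is at most
\[
(2e\kappa^2)^{n/2}(7\kappa/\eta)^{n/2}(4\eta)^{3n/4}=(C\kappa^6\eta)^{n/4}.
\]
Choose $\eta=c\kappa^{-6}$.

For (iv), suppose that $2q$ columns $y_j$ lie within $\sqrt\tau$ of $\ker P$. Their images $P_0y_j=P_0e_j$ then lie within $\sqrt\tau$ of a $q$-dimensional subspace of the range of $P_0$, which we identify with $\RR^m$. Take a $\sqrt\tau$-net of the projections of $\RR^m$ of rank $m-q$. Some member $Q$ has $\|QP_0e_j\|\le3\sqrt\tau$ for all these $j$. Since $m-q\ge\max\{n/2,2m/3\}$, for fixed $Q$ and $j$ this has probability at most $(49\tau)^{m/3}$. The columns are independent, so the total is at most
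\[
p^{2q}(5/\sqrt\tau)^{mq}(49\tau)^{2mq/3}\le(C\tau^{1/6})^{mq}.
\]
This is below $e^{-n}$ for small $\tau$.
\end{proof}

\subsection{A deviation bound over all factor spaces}

For $P\in\cP$, define
\[
a_j=\|P\mu_j\|^2,\qquad X=\sum_j\min\{a_j,1\}=p\,\cR(P),\qquad J=\{j:a_j>16\},
\]
\[
x_j(P)=\|Pe_j\|^2+2e_j^\top P\mu_j\,\mathbf 1\{j\notin J\}.
\]
Then $|J|\le X$ and $\sum_{j\notin J}a_j\le16X$. For $j\notin J$ we have $r_j(P)=x_j(P)+a_j$.

\begin{lemma}\label{lem:dev}
Fix $\epsilon\in(0,1]$ and suppose that $c_0\le c\epsilon^2$. Let $g_j(x,x')$ be fixed continuous functions that are 1-Lipschitz in $x$ and vanish when $x=x'$. For nonrandom $P$, put
\[
\Xi(P)=\sum_j\big\{g_j(x_j(P),x_j^0)-\EE g_j(x_j(P),x_j^0)\big\}.
\]
With high probability, $|\Xi(P)|\le\epsilon X+Cq\kappa/\epsilon$ for all $P\in\cP$.
\end{lemma}

\begin{proof}
We use symmetrization and contraction \cite[Lemma 6.3 and Theorem 4.12]{lt} in the following form. Suppose that $f_j$ and $t_j(\vartheta)$ depend only on $e_j$, and that $f_j$ is 1-Lipschitz with $f_j(0)=0$. For independent random signs $\sigma_j$ and $\lambda>0$,
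\begin{equation}\label{eq:contr}
\EE\exp\Big(\lambda\sup_\vartheta\Big|\sum_j\{f_j(t_j(\vartheta))-\EE f_j(t_j(\vartheta))\}\Big|\Big)
\le\EE\exp\Big(4\lambda\sup_\vartheta\Big|\sum_j\sigma_jt_j(\vartheta)\Big|\Big).
\end{equation}
Write $\Xi=\Xi_1+\Xi_2$, where $\Xi_1$ is defined like $\Xi$ with $\|Pe_j\|^2$ in place of $x_j(P)$.

\emph{The noise term.} Apply \eqref{eq:contr} with $f_j(t)=g_j(x_j^0+t,x_j^0)$ and $t_j(P)=e_j^\top(P-P_0)e_j$. Put $H=\sum_j\sigma_je_je_j^\top$. Since $\|P-P_0\|_*\le2q$,
\[
\Big|\sum_j\sigma_jt_j(P)\Big|\le2q\|H\|\le4q\max_u|u^\top Hu|,
\]
where $u$ ranges over a $1/4$-net of the sphere of size at most $9^n$. The variable $nu^\top Hu$ is a sum of $p$ independent $\chi^2_1$ variables with random signs. Hence $\EE\exp(snu^\top Hu)\le\exp(Cps^2)$ for $|s|\le1/4$. Take $\lambda=n/(64q\kappa)$, which corresponds to $s=1/(4\kappa)$. The right side of \eqref{eq:contr} is then at most $e^{Cn}$. By Markov's inequality, $\sup_P|\Xi_1(P)|\le Cq\kappa$ with high probability.

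\emph{The cross term.} For every subset $J$, fix a matrix $O$ whose $k\le q$ columns are an orthonormal basis of the row space of $M_{J^c}$. Let $o_j^\top$, $j\notin J$, be its rows. For any $P\in\cP$ and $N\in\RR^{n\times k}$, let $\Xi_2(P,J,N)$ be the centered version of
\[
\sum_{j\notin J}\big\{g_j(\|Pe_j\|^2+2e_j^\top No_j,\,x_j^0)-g_j(\|Pe_j\|^2,\,x_j^0)\big\}.
\]
Then $\Xi_2(P)$ is its value at the set $J$ determined by $P$ and at $N=PM_{J^c}O$. For that choice, $\|N\|_F^2\le16X$.

Fix $P$, $J$ and $\ell>0$. Apply \eqref{eq:contr} with $t_j(N)=2e_j^\top No_j$ over $\|N\|_F^2\le\ell$. The matrix $\sqrt n\sum_{j\notin J}\sigma_je_jo_j^\top$ is standard Gaussian of size $n\times k$. By Gaussian concentration of its Frobenius norm, the right side of \eqref{eq:contr} is at most $\exp(8\lambda\sqrt{\ell q}+32\lambda^2\ell/n)$. So, except with probability $e^{-t}$,
\begin{equation}\label{eq:cross}
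\sup_{\|N\|_F^2\le\ell}|\Xi_2(P,J,N)|\le8\sqrt\ell\,\big(\sqrt q+\sqrt{2t/n}\big).
\end{equation}
Take a union bound over $P$ in a $\kappa^{-1}$-net of $\cP$, all $J$, and $\ell\in\{1,\ldots,16p\}$, with
\[
t=nq\log(5\kappa)+|J|\log p+\log(16p)+n.
\]
Since $\sum_Jp^{-|J|}\le e$, the total failure probability is at most $e^{1-n}$. Also $t/n\le Cq\kappa+c_0|J|$.

Now let $P$ be arbitrary and let $P'$ be a nearest net point. Then $\|P-P'\|_*\le2q/\kappa$. On the event $\|E\|\le3\kappa$,
\[
|\Xi_2(P,J,N)-\Xi_2(P',J,N)|\le2\|P-P'\|_*(\|E\|^2+\kappa^2)\le40q\kappa .
\]
Use \eqref{eq:cross} at $P'$, with the $J$ and $N$ determined by $P$ and with $\ell\le16X+1$. This gives
\[
|\Xi_2(P)|\le40q\kappa+C\sqrt{(X+1)(q\kappa+c_0X)}\le\epsilon X+Cq\kappa/\epsilon.\qedhere
\]
\end{proof}

\subsection{A criterion for accuracy}

Call $(P,d)$ \emph{feasible} if $P\in\cP$ and $d_j\ge r_j(P)$ for all $j$. For such a pair, let $\bar d_j$ be the point of $[\tau,30]$ nearest to $d_j$. Write $x_j=x_j(P)$ and
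\[
w_j=\bar d_j-x_j,\qquad W=\sum_jw_j,\qquad \delta_j=\log(\bar d_j/x_j^0).
\]
Work on the event of Lemma \ref{lem:gauss}, where $|x_j|\le2+8\sqrt2<14$. If $j\notin J$, then $r_j\le(4+\sqrt2)^2<30$, so $w_j\ge r_j-x_j=a_j$. If $j\in J$, then $r_j\ge(4-\sqrt2)^2>6$ and $x_j\le2$, so $w_j\ge4$. Therefore
\begin{equation}\label{eq:W}
w_j\ge0,\qquad X\le W,\qquad\#\{j:d_j>30\}\le W,\qquad\#\{j:d_j<\tau\}<2q.
\end{equation}

\begin{lemma}\label{lem:cert}
With high probability, every feasible pair satisfies
\begin{gather}
W/60-Cq\kappa\le\sum_j\delta_j\le C(W+q\kappa),\label{eq:cert}\\
\sum_j(e^{-\delta_j}-1)\le Cb-cW.\label{eq:cert2}
\end{gather}
\end{lemma}

\begin{proof}
Let $\phi$ equal $\log$ on $[\tau,\infty)$, continued by its tangent line below $\tau$. Then $\phi'(x)=1/\max\{x,\tau\}$. Put $\alpha_j=\phi(x_j)-\phi(x_j^0)$ and $\gamma_j=\phi(\bar d_j)-\phi(x_j)$. We have
\[
\delta_j=\alpha_j+\gamma_j,\qquad w_j/30\le\gamma_j\le w_j/\tau.
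\]
For nonrandom $P$, the variables $\|Pe_j\|^2$ and $x_j^0$ have the same law. By symmetry, $\EE\,\phi'(\|Pe_j\|^2)e_j^\top P\mu_j=0$. Since $\phi'$ is $\tau^{-2}$-Lipschitz, Taylor's formula gives $|\EE\alpha_j|\le2a_j\mathbf 1\{j\notin J\}/(\tau^2n)$. Apply Lemma \ref{lem:dev} to $\tau\{\phi(x)-\phi(x')\}$. For any fixed $\epsilon$ and small enough $c_0$, we obtain
\begin{equation}\label{eq:alpha}
\Big|\sum_j\alpha_j\Big|\le\epsilon X+C_\epsilon q\kappa .
\end{equation}
With $\epsilon\le1/60$ and $X\le W$, this proves \eqref{eq:cert}.

Next, $\alpha_j^2\le C\min\{(x_j-x_j^0)^2,1\}$, because $|x_j-x_j^0|\le16$. For nonrandom $P$,
\[
\EE(x_j-x_j^0)^2=\frac{2\|P-P_0\|_F^2}{n^2}+\frac{4a_j\mathbf 1\{j\notin J\}}n,
\qquad\|P-P_0\|_F^2\le2q .
\]
So Lemma \ref{lem:dev}, applied to $\frac12\min\{(x-x')^2,1\}$, gives $\sum_j\alpha_j^2\le\epsilon X+C_\epsilon b$. Both $\alpha_j$ and $\gamma_j$ are bounded by absolute constants. Hence
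\[
e^{-\delta_j}-1=(e^{-\alpha_j}-1)-e^{-\alpha_j}(1-e^{-\gamma_j})\le-\alpha_j+C\alpha_j^2-cw_j .
\]
Sum over $j$, use \eqref{eq:alpha}, and take $\epsilon$ to be a small absolute constant. This proves \eqref{eq:cert2}.
\end{proof}

\begin{lemma}\label{lem:law}
Let $b_*\ge q\kappa$ be nonrandom. Suppose that, with high probability, an estimator $(P,d)$ is feasible and has $W\le Cb_*$. Then $\cR(P)\le Cb_*/p$ with high probability. For all 1-Lipschitz $g_j:\RR\to[-1,1]$,
\begin{equation}\label{eq:law}
\EE\Big|\sum_j\big\{g_j(d_j)-\EE g_j(\chi^2_m/n)\big\}\Big|\le Cb_* .
\end{equation}
Consequently $\cD(d)\le C\sqrt n\,b_*/p$ and $\cE(d)\le C(n^{-1/2}+b_*/p)$.
\end{lemma}

\begin{proof}
The first claim follows from $X\le W$. By \eqref{eq:W},
\[
\sum_j|g_j(d_j)-g_j(x_j)|\le2(2q+W)+W.
\]
Let $P$ be nonrandom. For $j\in J$, $x_j$ has the same law as $x_j^0$. For $j\notin J$, $nr_j$ is a noncentral $\chi^2_m$ variable. So $r_j$ is stochastically larger than $x_j^0$, and their means differ by $a_j$. A monotone coupling gives $|\EE g_j(r_j)-\EE g_j(x_j^0)|\le a_j$. As $x_j=r_j-a_j$, we get $|\EE g_j(x_j)-\EE g_j(x_j^0)|\le2a_j$.

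Lemma \ref{lem:dev}, applied to $g_j(x)-g_j(x')$, now shows that with high probability
\[
\Big|\sum_j\{g_j(x_j)-g_j(x_j^0)\}\Big|\le33X+Cq\kappa\qquad\text{for all }P\in\cP.
\]
The $x_j^0$ are independent copies of $\chi^2_m/n$, so $\sum_jg_j(x_j^0)$ has variance at most $2\kappa^2$. The exceptional events contribute at most $Cpe^{-cn}\le C$ to the expectation. This proves \eqref{eq:law}. The bound is uniform in $M$, so it also holds for random $M$.

For $\cD$, take $g_j(x)=f_j(\sqrt n\,x)/\sqrt n$, where $f_j$ nearly attains the $j$th supremum with a positive difference. For $\cE$, take $g_j(x)=\frac34\min\{|nx/m-1|,1\}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ml}}\label{s:ml}

\subsubsection{Existence}
General conditions are given in \cite{rs}; we include a short argument for our setting. Almost surely, all principal submatrices of $S$ of order $q+1$ have eigenvalues at least some $s_*>0$. Consider a candidate $\Sigma'=\Lambda'\Lambda'^\top+\Psi'$ and put $t=\Tr\Sigma'^{-1}S$, so that $S\preceq t\Sigma'$.

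Any $q+1$ indices support a unit vector $v$ with $\Lambda'^\top v=0$, and then $s_*\le t\,v^\top\Psi'v$. So the set $T=\{j:t\psi'_j<s_*\}$ has at most $q$ elements. Therefore
\[
2t\Sigma'\succeq S+s_*\diag(\mathbf 1\{j\notin T\})\succeq s_{**}I,
\]
where $s_{**}>0$ depends only on $S$, since each of the finitely many middle matrices is positive definite. If $\theta_i$ are the eigenvalues of $\Sigma'$, it follows that $F(\Sigma')\ge\sum_i\{\log\theta_i+s_{**}/(2p\theta_i)\}$. The sublevel sets in $(\Lambda',\Psi')$ are thus compact, and the minimum is attained.

\subsubsection{Optimality conditions}
Put $K=\hat\Sigma^{-1}$ and let $G=K-KSK$ be the gradient of $F$. At a minimizer,
\[
G\hat\Lambda=0,\qquad G_{jj}\ge0,\qquad\hat\psi_jG_{jj}=0.
\]
These imply $\Tr G\hat\Sigma=0$ and $\hat\Sigma-S=\hat\Sigma G\hat\Sigma=\hat\Psi G\hat\Psi$. Hence
\begin{equation}\label{eq:kkt}
\Tr KS=p,\qquad\diag\hat\Sigma=\diag S,\qquad SK\hat\Lambda=\hat\Lambda .
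\end{equation}
Suppose that $\hat\Lambda$ had rank below $q$. Then every $\hat\Sigma+vv^\top$ would be a candidate, so $G\succeq0$. Together with $\Tr G\hat\Sigma=0$, this would give $\hat\Sigma=S$, which is singular because $p>n$. So $\hat\Lambda$ has rank $q$.

By \eqref{eq:kkt}, $Y^\top\hat Z=\hat\Lambda$, and so $\hat P\in\cP$. Also $\hat Z^\top\hat Z=\hat\Lambda^\top K\hat\Lambda\preceq I$, which gives $\hat Z\hat Z^\top\preceq I-\hat P$. Thus
\[
r_j(\hat P)\le s_{jj}-\|\hat Z^\top y_j\|^2=s_{jj}-(\hat\Lambda\hat\Lambda^\top)_{jj}=\hat\psi_j .
\]
So $(\hat P,\hat\psi)$ is feasible. Below, $a_j$, $X$, $W$, $\bar d_j$ and $\delta_j$ refer to this pair. We work on the events of Lemmas \ref{lem:gauss} and \ref{lem:cert}. The set $T=\{j:\hat\psi_j<\tau\}$ has fewer than $2q$ elements.

\subsubsection{Two bounds on the fitted precision matrix}
Let $j\in T$ and let $k$ be the $j$th column of $K$. Split $k=k'+k''$ into its parts on and off $T$. The inequalities $G_{jj}\ge0$ and $\hat\Psi\preceq\hat\Sigma$ give
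\[
\|P_0Ek\|^2\le k^\top Sk\le K_{jj},\qquad\tau\|k''\|^2\le k^\top\hat\Psi k\le K_{jj}.
\]
Hence $\|P_0Ek'\|\le C\kappa\sqrt{K_{jj}}$. Since $K_{jj}\le\|k'\|$, Lemma \ref{lem:gauss}(iii) yields
\begin{equation}\label{eq:Kjj}
K_{jj}\le C\kappa^{14}\qquad(j\in T).
\end{equation}

Write $I-P_0=U_0U_0^\top$ with $U_0$ of size $n\times q$, and set $A=Y^\top U_0$. We claim that
\begin{equation}\label{eq:AKA}
\Tr A^\top KA\le C(q\kappa^2+X).
\end{equation}
For a column $u$ of $U_0$, split $Y^\top u=Y^\top(I-\hat P)u+Y^\top\hat Pu$. Since $YKY^\top\hat Z=\hat Z$, the first part $v$ has $v^\top Kv=\|(I-\hat P)u\|^2\le1$. For the second part we use the general bound
\begin{equation}\label{eq:var}
v^\top Kv=\sup_z\,(2z^\top v-z^\top\hat\Sigma z)\le\sum_jv_j^2/\hat\psi_j,
\end{equation}
with $0/0=0$. This gives
\[
\Tr A^\top KA\le2q+2\sum_j\|U_0^\top\hat Py_j\|^2/\hat\psi_j .
\]
By feasibility, every summand is at most 1. For $j\notin T$ it is also at most $2(a_j+\|U_0^\top\hat Pe_j\|^2)/\tau$. Since $\|U_0^\top\hat PE\|_F^2\le9q\kappa^2$, \eqref{eq:AKA} follows.

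\subsubsection{Comparison with observed factors}
Let $\bar D=\diag(\bar d_j)$ and $B=[A,\ \sqrt\tau I_T]$. Then $B$ has at most $3q$ columns and $\bar D+AA^\top\preceq\hat\Sigma+BB^\top$. The inequality between arithmetic and geometric means, with \eqref{eq:Kjj} and \eqref{eq:AKA}, gives
\begin{align}
\log\det(\bar D+AA^\top)-\log\det\hat\Sigma
&\le\log\det(I+B^\top KB)\notag\\
&\le3q\log(1+C\kappa^{14}+CX/q)\le Cq\kappa+C\sqrt{qX}.\label{eq:c1}
\end{align}

Now consider the candidate $\Sigma_0=D_0+AA^\top$, where $D_0=\diag(x_j^0)$. Since $S=AA^\top+Y^\top P_0Y$,
\[
\Tr\Sigma_0^{-1}S\le q+\Tr D_0^{-1}Y^\top P_0Y=q+p.
\]
So $F(\hat\Sigma)\le F(\Sigma_0)$ and \eqref{eq:kkt} imply
\begin{equation}\label{eq:c2}
\log\det\hat\Sigma\le\log\det\Sigma_0+q .
\end{equation}

The map $t\mapsto\log\det(\diag(e^{t_j})+AA^\top)$ is convex. Indeed, expansion in principal minors writes it as the logarithm of a nonnegative combination of exponentials of linear forms. This device is familiar from the theory of Brascamp--Lieb inequalities \cite{barthe}. At $t_j=\log x_j^0$, its partial derivatives are $\omega_j=x_j^0(\Sigma_0^{-1})_{jj}\in[0,1]$. They satisfy $\sum_j(1-\omega_j)=\Tr\Sigma_0^{-1}AA^\top\le q$. Since $\delta_j\le\log60$,
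\begin{equation}\label{eq:c3}
\log\det(\bar D+AA^\top)-\log\det\Sigma_0\ge\sum_j\omega_j\delta_j\ge\sum_j\delta_j-q\log60 .
\end{equation}

Combining \eqref{eq:c1}--\eqref{eq:c3} with \eqref{eq:cert} and $X\le W$ gives $W\le Cq\kappa+C\sqrt{qW}$. Hence $W\le Cq\kappa$. Lemma \ref{lem:law} with $b_*=q\kappa$ proves (a) and (b).

\subsubsection{The covariance matrix}
Assume the hypotheses of (c). There are now at most $e^{2c_0n}$ sets of size $2q$. With high probability, each such set $T'$ has $\|E_{T'}\|\le2$, and the smallest singular value of $P_0E_{T'}$ is at least $1/2$. The proof of \eqref{eq:Kjj} then gives $K_{jj}\le C\kappa^2$ for $j\in T$. Also $Z^\top Z\succeq(n/16)I$ with high probability, so $\Lambda\Lambda^\top\preceq16M^\top M$.

We have $M^\top M=(A-E^\top U_0)(A-E^\top U_0)^\top$. Split the rows of $E^\top U_0$ into those in $T$ and the rest, and use \eqref{eq:var} for the rest. With \eqref{eq:AKA}, this gives
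\[
\Tr\Lambda^\top K\Lambda\le C\Big(\Tr A^\top KA+\|E_T\|^2\sum_{j\in T}K_{jj}+q\|E\|^2\Big)\le Cq\kappa^2 .
\]
By \eqref{eq:var} again, $\Tr K\le\sum_j1/\max\{\hat\psi_j,\tau\}+Cq\kappa^2$. Optimality gives $\log\det\hat\Sigma-\log\det\Sigma\le\Tr\Sigma^{-1}S-p$. So with high probability,
\[
2\KL=\Tr K\Sigma-p+\log\frac{\det\hat\Sigma}{\det\Sigma}
\le Cq\kappa^2+\Big(\sum_j\frac1{\max\{\hat\psi_j,\tau\}}-p\Big)_++|\Tr\Sigma^{-1}S-p| .
\]
Apply \eqref{eq:law} to $\tau^2/\max\{x,\tau\}$ and use $\EE(n/\chi^2_m)=n/(m-2)\le1+Cq/n$. The middle term then has mean at most $Cq\kappa^2$. The last has mean at most $\sqrt2\kappa$, because $n\Tr\Sigma^{-1}S\sim\chi^2_{np}$. Divide by $p$. The exceptional event adds at most $1/p\le q/n$ to the truncated risk, and (c) follows.\qed

\subsection{Proof of Theorem \ref{thm:alg}}\label{s:alg}

Work on the events of Lemmas \ref{lem:gauss} and \ref{lem:cert}. Since $s_{jj}\ge r_j(P)$ for every $P$, the pair $(P^{(t)},d^{(t)})$ is feasible for $t\ge1$. We write $d=d^{(t)}$, and $P^+$, $d^+$ for the next iterate.

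\subsubsection{The uniquenesses do not collapse}
We show by induction that
\begin{equation}\label{eq:floor}
1/d_j^{(t)}\le C_1\kappa\quad\text{for all $j$ and $t$},\qquad C_1=4+1/\tau .
\end{equation}
This holds at $t=0$, because $s_{jj}\ge x_j^0\ge1/2$. Suppose that it holds for $d$. Fewer than $2q$ entries of $d$ are below $\tau$. So Lemma \ref{lem:gauss}(i,ii) gives
\[
\|ED^{-1/2}\|^2\le9\kappa^2/\tau+10C_1\kappa^2.
\]
We have $(I-P^+)YD^{-1/2}=YD^{-1/2}VV^\top$, and the $j$th column of $VV^\top$ has squared norm $h_j$. Apply $P_0$ to the $j$th column of this identity. By the triangle and Cauchy--Schwarz inequalities,
\[
\frac12\le x_j^0\le\Big(\sqrt{r_j(P^+)}+\|ED^{-1/2}\|\sqrt{h_jd_j}\Big)^2
\le\big(r_j(P^+)+40\kappa h_jd_j\big)\Big(1+\frac{\|ED^{-1/2}\|^2}{40\kappa}\Big).
\]
Together with $s_{jj}\ge1/2$, this gives $1/d_j^+\le2+\kappa/(2\tau)+C_1\kappa/2\le C_1\kappa$.

\subsubsection{Descent and stopping}
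Let $\Phi(d)=\sum_j\log(d_j/x_j^0)$ and take $t\ge1$. By the Eckart--Young theorem, $P^+$ minimizes $\sum_jr_j(P)/d_j$ over $\cP$. Compare it with $P_0$, and use $\log x\le x-1$ and $\sum_jh_j=q$. We get
\[
\Phi(d^+)-\Phi(d)\le\sum_j(x_j^0/d_j-1)+40q\kappa .
\]
If $d_j\ge\tau$, then $x_j^0/d_j\le e^{-\delta_j}$. By \eqref{eq:W} and \eqref{eq:floor}, the other indices contribute at most $4C_1q\kappa$. So \eqref{eq:cert2} gives
\begin{equation}\label{eq:descent}
\Phi(d)-\Phi(d^+)\ge cW-Cb,
\end{equation}
where $W$ refers to $(P^{(t)},d^{(t)})$. If the iteration stops at $t$, the left side is at most $b$, and so $W\le Cb$.

It remains to bound the number of steps. By \eqref{eq:W}, \eqref{eq:floor} and $d_j\le s_{jj}$,
\[
-2q\log(C_1\kappa)\le\Phi(d)-\sum_j\delta_j\le LW .
\]
By \eqref{eq:cert}, there is therefore an absolute $C_2$ such that $\tilde\Phi=\Phi+C_2b$ satisfies
\[
1\le\tilde\Phi(d)\le CL(W+b).
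\]
If the iteration does not stop at $t$, the decrease in $\Phi$ exceeds $b$. With \eqref{eq:descent}, it is then at least $c(W+b)\ge c\tilde\Phi(d)/L$. So $\tilde\Phi$ contracts by a factor $1-c/L$ at each such step. Since $\tilde\Phi(d^{(1)})\le CpL$, there are at most $CL\log(pL)$ of them. Lemma \ref{lem:law} with $b_*=b$ completes the proof.\qed

\section{Supplement to the performance evaluations}\label{s:low}

We prove Theorem \ref{thm:low} by bounding Bayes risks. Let $s_0$ be a small absolute constant, chosen before $c_0$. We use $s=s_0\min\{1,1/\rho\}$ for the uniquenesses and $s=s_0$ for the factor space. Set
\[
\beta=\sqrt{s/(np)},\qquad\zeta=q\beta=\rho\sqrt{s/n}\le\sqrt{s_0}/4 .
\]
Given labels $\xi\in\{0,1\}^p$, draw the rows of $\Lambda$ independently from $\cN(0,\xi_j\beta I_q)$ and put $\psi_j=1-\zeta\xi_j$. Conditionally on $\xi$ and $Z$, the columns of $\sqrt nY$ are independent with laws
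\[
\cN(0,I+\xi_j\Delta),\qquad\Delta=\beta(ZZ^\top-qI).
\]
Let $\mathsf Q$ be the law under which all columns are $\cN(0,I)$. The event $\cG=\{\|Z\|\le2\sqrt n\}$ fails with probability at most $e^{-n/8}$. On $\cG$,
\begin{equation}\label{eq:Delta}
\|\Delta\|\le4n\beta\le4\sqrt s,\qquad\|\Delta\|_F^2\le17sqn/p,\qquad\Delta^2\preceq4n\beta\Delta+5nq\beta^2I .
\end{equation}
The last bound follows from $(ZZ^\top-qI)^2\preceq4nZZ^\top+q^2I$.

\subsection{The information about the labels}

We use the second moment method, as in \cite{cmw}. Let $\mathsf P_\xi$ be the law of $\sqrt nY$ given $\xi$ and $\cG$, and let $k=\sum_j\xi_j$. Let $Z'$ be an independent copy of $Z$, with corresponding $\Delta'$ and $\cG'$. Gaussian integration gives
\[
\int\Big(\frac{d\mathsf P_\xi}{d\mathsf Q}\Big)^2d\mathsf Q
=\EE\big[\det(I-\Delta\Delta')^{-k/2}\,\big|\,\cG,\cG'\big].
\]
For $\|B\|\le1/2$ we have $-\log\det(I-B)\le\Tr B+\|B\|_F^2$. Also $\|\Delta\Delta'\|_F^2=\Tr\Delta^2\Delta'^2$. By \eqref{eq:Delta}, the logarithm of the integrand is therefore at most
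\[
\Tr\{(ZZ^\top-qI)\Gamma\}+43s^2q^2,\qquad\Gamma=\tfrac12k\beta(\Delta'+4n\beta\Delta'^2).
\]
On $\cG'$ we have $\|\Gamma\|\le p\beta\|\Delta'\|\le4s\le1/4$ and $\|\Gamma\|_F^2\le p^2\beta^2\|\Delta'\|_F^2\le17s^2q$.

Now drop the indicator of $\cG$ and integrate over $Z$. Since $\EE e^{t(\chi_1^2-1)}\le e^{2t^2}$ for $|t|\le1/4$, the trace term contributes a factor of at most $\exp(2q\|\Gamma\|_F^2)\le\exp(34s^2q^2)$. By Jensen's inequality,
\[
\KL(\mathsf P_\xi\|\mathsf Q)\le77s^2q^2-2\log\Pr(\cG)\le77s^2q^2+4e^{-n/8}.
\]

Let the labels be independent fair bits, and let $I_j$ be the mutual information between $\xi_j$ and $Y$ given $\cG$. By independence, $\sum_jI_j$ is at most the information between $\xi$ and $Y$ given $\cG$. The last display bounds that quantity. For any statistics $H_j\in[-1,1]$, Pinsker's inequality now gives
\begin{equation}\label{eq:info}
\frac1p\sum_j\EE(1-2\xi_j)H_j\le e^{-n/8}+\Big(\frac2p\sum_jI_j\Big)^{1/2}\le14s\rho .
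\end{equation}
The exponential terms are absorbed because $s\rho\ge s_0/\sqrt p$ and $p\le e^{c_0n}$.

\subsection{The uniquenesses}

Here $s\rho=s_0\min\{\rho,1\}$ and $\sqrt n\,\zeta=\sqrt{s_0}\min\{\rho,\sqrt\rho\}$.

First let $H_j=1$ if $nd_j/m>1-\zeta/2$, and $H_j=-1$ otherwise. By \eqref{eq:info}, the event $H_j\ne1-2\xi_j$ has probability at least $1/4$ on average over $j$. On this event $|nd_j/(m\psi_j)-1|\ge\zeta/2$. So the prior mean of $\cE(d)$ is at least $\zeta/8$, which is the third bound.

Next let $f(x)$ be the point of $[-1,1]$ nearest to $x-m/\sqrt n$, and put
\[
\eta=\EE f(\chi^2_m/\sqrt n)-\EE f\big((1-\zeta)\chi^2_m/\sqrt n\big).
\]
The function $f$ is nondecreasing, and $\Pr(0\le\chi^2_m-m\le\sqrt n)\ge c$. Therefore
\[
\eta\ge c\min\{1,\sqrt n\,\zeta\}\ge c\sqrt{s_0}\min\{\rho,1\}.
\]
Take $H_j=f(\sqrt n\,d_j)$. In the definition of $\cD$, use the test function $x\mapsto f(\psi_jx)$ for variable $j$. This shows that the left side of \eqref{eq:info} is at least $\eta/2$ minus the prior mean of $\cD(d)$. That mean is thus at least $(c\sqrt{s_0}-14s_0)\min\{\rho,1\}$. For small $s_0$ this is the second bound.

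\subsection{The factor space}

Take $s=s_0$ and all $\xi_j=1$, so that $\Psi=(1-\zeta)I$ is known. By \eqref{eq:Delta}, on $\cG$ the law of $\sqrt nY$ given $Z$ has divergence at most $p\|\Delta\|_F^2/2\le9sqn$ from $\mathsf Q$. Hence the law of $(Z,\sqrt nY)$ given $\cG$ has divergence at most $9sqn+1$ from the product of the standard Gaussian law and $\mathsf Q$.

Under that product law, $\|PZ\|_F^2\sim\chi^2_{mq}$ for any estimator $P$. Apply the inequality $\EE_\nu g\le\KL(\nu\|\nu')+\log\EE_{\nu'}e^g$ with $g=-\|PZ\|_F^2/2$. This gives
\[
\EE\big[\|PZ\|_F^2\,\big|\,\cG\big]\ge mq\log2-18sqn-2\ge nq/3 .
\]
On $\cG$ we have $\|PZ\|_F^2\le4nq$. Independently of $Z$, $\Lambda^\top\Lambda\succeq(\beta p/16)I$ except with probability $e^{-p/32}$. Therefore
\[
\frac1p\sum_j\EE\|P\mu_j\|^2=\frac{\EE\|PZ\Lambda^\top\|_F^2}{np}
\ge\Pr(\cG)\,\frac\zeta{16}\Big(\frac13-4e^{-p/32}\Big)\ge\frac\zeta{100}.
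\]
Finally, $\psi_j\le1$, $\min\{a,1\}\ge a-a^2$ and $\EE\|\mu_j\|^4\le9\zeta^2$. So the Bayes risk for $\cR$ is at least $\zeta/100-9\zeta^2\ge\zeta/200$ for small $s_0$. Since $\zeta=\sqrt{s_0}\,q/\sqrt{np}$, this is the first bound.\qed

\end{document}
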